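# Measurable embeddings between outer automorphism groups of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\ge 6$ and $M\ge 2$. We prove that every measurable embedding of $\mathrm{Out}(F_N)$ into $\mathrm{Out}(F_M)$ comes from realizing $F_M$ as a finite-index subgroup of $F_N$. In particular, one exists exactly when $N-1$ divides $M-1$. We deduce that if a countable group measurably contains $\mathrm{Out}(F_N)$ and measurably embeds in some $\mathrm{Out}(F_M)$, then it has a subgroup virtually isomorphic to $\mathrm{Out}(F_N)$. For $N\ge6$, this extends the measure equivalence superrigidity theorem of Guirardel and Horbez.

## 1. Introduction

Measure equivalence has a one-sided version, which plays the role of the inclusion of a subgroup of arbitrary index.

**Definition 1.1.** Let $\Gamma,\Lambda$ be countable groups. A *coupling from $\Gamma$ to $\Lambda$* is a nonzero standard $\sigma$-finite measure space with a measure-preserving action of $\Gamma\times\Lambda$, where each factor acts freely with a Borel fundamental domain, and that of $\Lambda$ has finite measure. If one exists, $\Gamma$ *measurably embeds* in $\Lambda$. If the fundamental domain of $\Gamma$ also has finite measure, the groups are *measure equivalent*.

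Guirardel and Horbez [GH, Theorem 1.2] showed that for $N\ge3$, a countable group measure equivalent to $\mathrm{Out}(F_N)$ is *virtually isomorphic* to it, that is, isomorphic up to finite-index subgroups and finite kernels. Our main theorem allows infinite covolume and lets the rank vary.

**Theorem 1.2.** *Let $N\ge6$, and let $\Lambda$ be a countable group that measurably embeds in $\mathrm{Out}(F_M)$ for some $M\ge2$. Then $\mathrm{Out}(F_N)$ measurably embeds in $\Lambda$ if and only if $\Lambda$ has a subgroup virtually isomorphic to $\mathrm{Out}(F_N)$. If $\Lambda$ is measure equivalent to $\mathrm{Out}(F_N)$, this subgroup can be chosen of finite index.*

This follows from a description of all couplings. Let $\mathrm{Cov}$ be the countable set of injective homomorphisms $\iota:F_M\to F_N$ with finite-index image, up to conjugation in $F_N$. The group $\mathrm{Out}(F_N)\times\mathrm{Out}(F_M)$ acts on it by $(\gamma,\psi)\iota=\gamma\circ\iota\circ\psi^{-1}$.

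**Theorem 1.3.** *Let $N\ge6$ and $M\ge2$. Every coupling from $\mathrm{Out}(F_N)$ to $\mathrm{Out}(F_M)$ admits an essentially unique equivariant measurable map to $\mathrm{Cov}$. Such a coupling exists if and only if $N-1$ divides $M-1$.*

### 1.1 Some history

The theorem of [GH] followed the rigidity theorems of Furman for higher rank lattices [Fur99] and of Kida for mapping class groups [Kid]. Measurable embeddings are in general much more flexible: by Gaboriau and Lyons [GaL], $F_2$ measurably embeds in every non-amenable group. Recently Gurieva [Gur] proved that a coupling from a non-exceptional mapping class group to itself is a measure equivalence. Abgrall, Gurieva and Horbez [AGH] treated embeddings between square-free right-angled Artin groups. For free groups, the $\ell^2$-Betti number computation of Gaboriau and Noûs [GN] rules out couplings when $M<N$. We know of no earlier restriction when $M>N$.

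On the algebraic side, Farb and Handel [FH] proved that finite-index subgroups of $\mathrm{Out}(F_N)$ are co-Hopfian for $N\ge4$. Homomorphisms between different ranks were studied by Bridson and Vogtmann [BV] and by Kielak [Kie]. In particular, a finite-index subgroup of $\mathrm{Out}(F_N)$ embeds in $\mathrm{Out}(F_M)$ whenever $N-1$ divides $M-1$ [BV, Proposition 2.5]. This gives the existence of couplings in Theorem 1.3.

### 1.2 Cocycles, and a consequence

We use only a weak form of injectivity, on a single free subgroup. Given a basis $x_1,\dots,x_N$, let $K\simeq F_2$ be the group of outer automorphisms $x_N\mapsto x_Nw$, with $w\in\langle x_1,x_2\rangle$ and the other $x_i$ fixed.

**Theorem 1.4.** *Let $N\ge6$ and $M\ge2$. Let $\mathrm{Out}(F_N)$ act on a standard probability space $X$ preserving the measure, and let $c:\mathrm{Out}(F_N)\times X\to\mathrm{Out}(F_M)$ be a measurable cocycle. Assume that the skew-product representation of $K$ on $L^2(X\times\mathrm{Out}(F_M))$ has no almost invariant vectors. Then there is an essentially unique measurable map $x\mapsto\iota_x\in\mathrm{Cov}$ such that*
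$$\iota_{\gamma x}\circ c(\gamma,x)=\gamma\circ\iota_x .\tag{1}$$

**Corollary 1.5.** *For $N\ge6$, the group $\mathrm{Out}(F_N)$ does not measurably embed in any $\mathrm{Aut}(F_M)$, nor in the mapping class group of any punctured hyperbolic surface of finite type.*

We do not settle the ranks $N=3,4,5$, because the proof needs property (T) for $\mathrm{Aut}(F_{N-2})$. Nor do we prove that, over an ergodic action, a cocycle violating the hypothesis of Theorem 1.4 is cohomologous into a finite group.

### 1.3 On the proof

In [GH], stabilizers of free splittings are recognized through maximality properties, which an embedding need not preserve. We use instead two commuting groups of twists $K_1,K_2$ such that $K_1$, $K_2$ and the diagonal $K_3$ of $K_1\times K_2$ are all conjugate. This is in the spirit of Gersten's obstruction to CAT(0) actions [Ger]. Products of groups of twists are also central in [HW, GH].

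Any quantity attached to these three groups has the same average over $X$, so it vanishes if it is additive. This excludes exponentially growing behaviour. Property (T) then shows that $K_1\times K_2$ acts on $F_M$ by twists of a splitting.

The number of spheres twisted by $K_i$ need not be additive, since two spheres can merge under the diagonal. Equality of the averages forces *every* sphere to merge, and each merger produces a pair of pants. These pairs of pants fit together into a finite cover.

### 1.4 Structure of the paper

Part I contains background on free groups and lemmas on cocycles. Part II constructs invariant splittings and the pairs of pants. Part III builds the cover and proves the theorems. We use structural results from [GH], but not its rigidity theorem.

# Part I. Preliminaries

## 2. Preliminaries on free groups

Throughout, $N\ge6$, $F=F_N$, $G=F_M$, $\Gamma=\mathrm{Out}(F)$ and $\Delta=\mathrm{Out}(G)$. In Sections 2.1 and 2.2, $B$ is a non-abelian free group of finite rank.

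### 2.1 Splittings and half-spaces

A *splitting* of $B$ is a minimal action on a simplicial tree without inversions. It is *free* if its edge groups are trivial; free splittings have no vertex of valence two. An oriented edge $e$ with trivial stabilizer has a *tail* $U_e\subset\partial B$, the clopen set of boundary points on the side of its origin. Such sets are called *half-spaces*. Two of them are *nested* if one, or its complement, contains the other or its complement. We use the following standard facts.

* The group $B$ acts freely on the proper nonempty clopen subsets of $\partial B$. Given half-spaces $U,U'$, all but finitely many translates of $U'$ are nested with $U$.
* A $B$-invariant nested family of half-spaces, closed under complement, is the family of tails of a free splitting. It has at most $6\operatorname{rk}B-6$ orbits. If three of its members partition $\partial B$, their edges end at a common trivalent vertex.
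* Consider a splitting with cyclic, possibly trivial, edge groups. Its vertex groups are finitely generated, and a non-trivial element fixes only finitely many vertices. For a vertex $w$, the set $\partial B\setminus\partial B_w$ is partitioned into open *branches*, one for each edge ending at $w$.
* Suppose $B_w\ne1$, and let $e_1,\dots,e_k$ be oriented edges ending at $w$, in distinct orbits and with trivial stabilizers. They can be pulled away from $w$ along a new edge, so $U_{e_1}\sqcup\dots\sqcup U_{e_k}$ is a half-space.

### 2.2 Free factor systems and boundaries

A *free factor system* $\mathcal F$ is the set of conjugacy classes of non-trivial vertex groups of a non-trivial free splitting. It is *sporadic* if this splitting can be chosen with one orbit of edges. A *proper factor* of $(B,\mathcal F)$ is a vertex group of a non-trivial free splitting in which $\mathcal F$ is elliptic, which is neither trivial nor conjugate into $\mathcal F$. We write $\mathrm{IA}(B)$ for the kernel of the action of $\mathrm{Out}(B)$ on $H_1(B;\mathbb Z/3)$.

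**(Q1)** [GH, Lemma 6.5] Let $R\le\mathrm{IA}(B)$. If a non-trivial $R$-invariant free splitting has no proper $R$-invariant free refinement, its vertex groups are elliptic in every $R$-invariant free splitting.

**(Q2)** [GH, Corollary 8.30] If $R\le\mathrm{IA}(B)$ preserves no non-trivial free splitting, the number of maximal $R$-invariant free factor systems is bounded in terms of $\operatorname{rk}B$.

**(Q3)** [GH22, Theorem 1], [GH, Proposition 2.5]; see also [HM]. Let $\mathcal F$ be non-sporadic, and suppose that $R\le\mathrm{Out}(B,\mathcal F)$ has no finite orbit of conjugacy classes of proper factors. Then some element of $R$ multiplies the length function of a non-trivial $B$-action on an $\mathbb R$-tree by a factor different from $1$.

*Boundary data* for a countable group $Q$ consist of:

* an action on a hyperbolic graph $\mathbb G$ with a base vertex $o$, for which we write $|q|=d(o,qo)$;
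* a countable $Q$-set $D$, each of whose points equivariantly determines a nonempty bounded subset of $\mathbb G$;
* a compact metrizable $Q$-space $Z$, a point $z_0\in Z$, an invariant Borel set $Z_\infty\subset Z$ and an equivariant Borel map $p:Z_\infty\to\partial\mathbb G$, such that $q_nz_0\to z\in Z_\infty$ implies $q_no\to p(z)$;
* equivariant Borel maps from $Z\setminus Z_\infty$ (the *witness map*) and from the distinct triples in $\partial\mathbb G$ (the *barycenter map*) to the nonempty finite subsets of $D$.

A free group $W$ has boundary data given by its Cayley tree, with $D=W$ and $Z=W\cup\partial W$.

**(Q4)** If $\mathcal F$ is non-sporadic, $\mathrm{Out}(B,\mathcal F)$ has boundary data in which $D$ is the set of conjugacy classes of proper factors. Here $\mathbb G$ is the relative free factor graph, $Z$ is compactified relative Outer space, and $Z_\infty$ is the set of arational trees. The map $p$ is given by [GH22, Theorem 3]. The witness and barycenter maps come from [Rey, Hor] and [GHL]; see [GH, Theorems 14.6 and 14.9].

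**(Q5)** In (Q4), there are Borel maps $\lambda_n:\partial\mathbb G\to\mathrm{Prob}(D)$ with $\|\lambda_n(q\xi)-q\lambda_n(\xi)\|_1\to0$ for all $q$ and $\xi$. Indeed [GH, Lemmas 13.10 and 13.13], building on [BGH], provide such maps towards measures on finite sets of simplices of relative Outer space. Each simplex in turn gives the nonempty finite set of proper factors that are vertex groups of its collapses.

### 2.3 Three groups of twists

A *sphere* is a non-separating one-edge free splitting of $F$ with an orientation of its edge. We write $\bar\alpha$ for the sphere $\alpha$ with the opposite orientation. One can write $F=F'*\langle s\rangle$ so that $\alpha$ is the orbit of the edge $e_s$ from $s^{-1}v$ to the vertex $v$ fixed by $F'$. The twists $s\mapsto su$, $u\in F'$, at the terminal end of $\alpha$ form a group $K_\alpha\simeq F_{N-1}$. The stabilizer of $\alpha$ normalizes $K_\alpha$ and induces all its automorphisms.

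A *tripod* is a triple of spheres ending at the first vertex of a free splitting whose quotient is a theta graph with vertex groups $1$ and $F_{N-2}$. The group $\Gamma$ acts transitively on ordered tripods.

Write $F=A*\langle s,t\rangle$, where $A$ has rank $N-2\ge4$. For $a\in A$, set
$$\kappa_1(a):s\mapsto sa,\qquad \kappa_2(a):t\mapsto ta,\qquad\kappa_3(a)=\kappa_1(a)\kappa_2(a),$$
all other basis elements being fixed. We fix the following subgroups of $\Gamma$:
$$K_i=\kappa_i(A),\qquad P=K_1\times K_2,\qquad L=P\rtimes\mathrm{Aut}(A).$$
Since $\kappa_3(a)$ fixes $ts^{-1}$, **the three homomorphisms $\kappa_i$ are conjugate in $\Gamma$**. There is a tripod $(\alpha_1,\alpha_2,\alpha_3)$ such that $K_1,K_2,K_3$ are corank one free factors of $K_{\alpha_1},K_{\alpha_2},K_{\bar\alpha_3}$. The group $K$ of Theorem 1.4 is $\kappa_1(C)$ for a rank two free factor $C$ of $A$.

**Lemma 2.1.** *The group $L$ has property (T).*

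*Proof.* The group $\mathrm{Aut}(A)$ has property (T), by [Nit] for $N=6$, [KNO] for $N=7$ and [KKN] for $N\ge8$. The passage to $L$ appears in [KNO]; here is a short argument.

Let $L$ act isometrically on a Hilbert space, and let $v$ be fixed by $\mathrm{Aut}(A)$. As $L=K_1K_2\mathrm{Aut}(A)$, it suffices to bound $\ell(a)=\|\kappa_i(a)v-v\|^2$. This function is $\mathrm{Aut}(A)$-invariant. It is therefore bounded on powers of basis elements, which are products of two primitive elements.

For $\varepsilon>0$, the function $e^{-\varepsilon\ell}$ is a trace on $A$. For small $\varepsilon$, the projections onto the fixed vectors of the basis elements have trace close to $1$ in the associated von Neumann algebra. Their meet then has trace at least $3/4$, so $e^{-\varepsilon\ell}\ge1/2$ on $A$. ∎

## 3. Preliminaries on cocycles

All actions on base spaces preserve a finite measure. We only consider countably many subgroups and countable sets, and we discard null sets without comment.

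### 3.1 Periodic points

Let a countable group act on $(X,\mu)$, with a cocycle $c$ to a countable group $Q$. Let $H$ be a subgroup and $D$ a countable $Q$-set. Then $H$ acts on $X\times D$ by $h(x,d)=(hx,c(h,x)d)$, preserving the product of $\mu$ and counting measure.

Let $\mathrm{Per}_H$ be the essential union of the $H$-invariant subsets with finite fibers over $X$. Equivalently, it is the union of the supports of the invariant $L^1$ functions, or of the invariant $L^2$ functions. We call $d$ *$H$-periodic at $x$* if $(x,d)\in\mathrm{Per}_H$.

**(P1)** *If $d_1,\dots,d_k$ are periodic at $x$, so is any $d$ with finite orbit under their common stabilizer in $Q$.* Indeed, if $(x,d_i)\in E_i$, with $E_i$ invariant with finite fibers, the same holds for $\{(x',qd):(x',qd_i)\in E_i\ \forall i\}$.

**(P2)** *We have $\gamma\,\mathrm{Per}_H=\mathrm{Per}_{\gamma H\gamma^{-1}}$.* Suppose $H$ is normal in $H'$. If a finite set is built equivariantly from the $H$-periodic points, possibly using an $H'$-periodic parameter, then its elements are $H'$-periodic.

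**(P3)** *Periodicity is unchanged by pulling back the cocycle along an equivariant non-singular map $Y\to X$.* To see this, pull back invariant sets and push forward finite invariant measures. In particular, for a cocycle independent of $x$, periodic points are points with finite orbit.

**(P4)** *If $H_1$ normalizes $H_2$, then $\mathrm{Per}_{H_1H_2}=\mathrm{Per}_{H_1}\cap\mathrm{Per}_{H_2}$.* Indeed the two projections onto invariant vectors commute, and are conditional expectations on their supports; apply their product to a positive function. Also, $\mathrm{Per}_H$ does not change on passing to a finite-index subgroup.

**(P5)** *Let $\nu$ be a measure on $X\times D$ with marginal at most $\mu$, stationary for a fully supported probability measure on $H$. Then $\nu$ is carried by $\mathrm{Per}_H$.* Its density lies in $L^2$, so it is invariant by strict convexity.

Given a standard Borel $Q$-space $Z$, we say that $H$ *preserves a measure on $Z$ at $x$* if $x$ lies in the essentially largest $H$-invariant set carrying an equivariant map to $\mathrm{Prob}(Z)$. By averaging, this too is unchanged by pullback and by passing to finite-index subgroups.

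**Reduction.** The periodic part of $X\times Qd$ is a countable union of invariant sets $Y$ of finite measure. Write $y\in Y$ as $(x,q(y)d)$. Then $q(hy)^{-1}c(h,x)q(y)$ is a cocycle on $Y$ with values in the stabilizer $Q_d$, which we call a *reduction* to $Q_d$. By (P3), $q(y)$ identifies its periodic points at $y$ with those of $c$ at $x$. Reduction also gives a meaning to preserving a measure on a $Q_d$-space.

**Lemma 3.1** (Adams–Spatzier [AS])**.** *If $H$ has property (T) and $Q$ acts on a countable tree, then almost everywhere some vertex is $H$-periodic.*

*Proof.* Otherwise, restrict to the invariant set where no vertex is periodic. Consider the Hilbert space spanned by vectors $\delta_v$ with $\langle\delta_v,\delta_w\rangle=e^{-\varepsilon d(v,w)}$. The constant field $\delta_o$ is almost invariant as $\varepsilon\to0$, so for some $\varepsilon$ there is a nonzero equivariant field $\xi$. The function $v\mapsto|\langle\xi(x),\delta_v\rangle|$ tends to $0$ as $d(o,v)\to\infty$. The set where it exceeds half its supremum is therefore bounded, and its center gives a periodic vertex. ∎

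### 3.2 Commuting subgroups

The next lemma combines Adams' barycenter argument [Ada] with the use of stationary measures in [GH22].

**Lemma 3.2.** *Let $c$ be a cocycle over $(Y,\mu)$ to a group $Q$ with boundary data. Periodic points are taken in $D$.*

1. *If $H$ has a periodic point almost everywhere, then $H$ is* tight*: $\mu\{|c(h,\cdot)|>R\}\to0$ as $R\to\infty$, uniformly in $h\in H$.*
2. *If $H$ has almost nowhere a periodic point, then $\inf_{h\in H}\mu\{|c(h,\cdot)|\le R\}=0$ for every $R$.*
3. *Let $H_1,H_2$ be commuting normal subgroups of $H'$, each having almost nowhere a periodic point. Then there is an $H'$-equivariant map from $Y$ to the subsets of $\partial\mathbb G$ of cardinality $1$ or $2$.*

*Proof.* (1) There is an equivariant family of nonempty finite subsets of $D$, hence of bounded subsets of $\mathbb G$. If the set at $y$ lies within distance $r(y)$ of $o$, then $|c(h,y)|\le r(y)+r(hy)$.

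(2) Fix a fully supported probability measure $m$ on $H$. The measures on $Y\times Z$ with marginal $\mu$ form a weak-$*$ compact subset of $L^1(Y;C(Z))^*$, on which $H$ acts continuously. Let $\nu$ be a limit point of
$$\nu_n=\frac1n\sum_{k=1}^n m^{*k}*(\mu\otimes\delta_{z_0}).$$
It is stationary, so the witness map and (P5) show that it is carried by $Y\times Z_\infty$. The closure of $\{qz_0:|q|\le R\}$ misses $Z_\infty$, so its $\nu_n$-mass tends to $0$ along a subsequence. This proves (2).

(3) Construct $\nu$ as above for $H_1$, and let $\bar\nu$ be its image in $Y\times\partial\mathbb G$. We claim that $\bar\nu$ is $H_2$-invariant.

Given $h\in H_2$, apply the same averages to the law of $(y,z_0,c(h,h^{-1}y)z_0)$. Since $h$ commutes with $H_1$, a subsequence converges to a measure on $Y\times Z\times Z$ whose two projections to $Y\times Z$ are $\nu$ and $h\nu$. It gives mass at least $\mu\{|c(h,\cdot)|\le R\}$ to the closure of $\{(qz_0,q'z_0):d(qo,q'o)\le R\}$. Any pair $(z,z')\in Z_\infty^2$ in this closure satisfies $p(z)=p(z')$. Letting $R\to\infty$ gives $h\bar\nu=\bar\nu$.

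Enumerate $H'=\{l_i\}$. The measure $\sum2^{-i}l_i\bar\nu$ is $H_2$-invariant; let $\eta_y$ be its conditional measures. Where $\eta_y^{\otimes3}$ charges distinct triples, the barycenter map produces $H_2$-periodic points. So $\eta_y$ is carried by at most two points. Its set of atoms is the union of those of all the $(l_i\bar\nu)_y$, and is therefore $H'$-equivariant. ∎

### 3.3 Cocycles to free groups

Let $W$ be a non-abelian free group of finite rank, and let $\tau,\tau'$ be $W$-valued cocycles over $Y$. We call $\tau$ *$H$-elementary at $y$* if $H$ preserves a measure on $\partial W$ at $y$. This holds as soon as some point with cyclic or trivial stabilizer in $W$ is periodic.

We write $\tau\approx_H\tau'$ at $y$ if $1\in W$ is $H$-periodic for the action $w\mapsto\tau w\tau'^{-1}$. By (P1) this is an equivalence relation. It preserves elementarity, since a measure can be transported by a finite set of intertwiners. As $W$ acts freely on its nonempty finite subsets, $\tau\approx_H1$ on an invariant set exactly when $\tau_{|H}$ is a coboundary there.

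In Lemmas 3.3 and 3.5, $C$ is a finitely generated group, $C\times C$ acts on $Y$, the subgroups $H_1,H_2$ are the factors, and $H_3$ is the diagonal.

**Lemma 3.3.** *Let $Y_i$ be the set where $\tau$ is not $H_i$-elementary. Then $Y_3=Y_1\sqcup Y_2$. Moreover $\tau\approx_{H_2}1$ on $Y_1$, and $\tau\approx_{H_1}1$ on $Y_2$.*

*Proof.* For $i=1,2$, the set $Z_i$ where $\tau\approx_{H_i}1$ is invariant under $C\times C$ and misses $Y_i$. Outside $Z_1\cup Z_2$, Lemma 3.2(3) shows that $\tau$ is elementary for the whole group.

Over $Z_2$ we may assume, after a cohomology, that $\tau$ is trivial on $H_2$. It then descends to the space $Y/H_2$ of ergodic components, on which $H_1$ and $H_3$ have the same action and cocycle. Averaging measures over the $H_2$-ergodic components gives $Y_1\cap Z_2=Y_3\cap Z_2$. The situation over $Z_1$ is symmetric. ∎

A *germ* $h:H\dashrightarrow W$ is a homomorphism defined on a finite-index subgroup of $H$, up to further restriction to finite index. Roots in $W$ are unique, so two representatives agree wherever both are defined, and having abelian image is a property of the germ. The group $W\times H$ acts on germs by $(w,a)h=\mathrm{ad}_w\circ h\circ\mathrm{ad}_a^{-1}$. A germ is *periodic for $\tau$* if it is $H$-periodic for the cocycle $(\tau(a,y),a)$.

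**Lemma 3.4.** *Let $H$ be finitely generated, and let $h,h'$ be non-abelian germs, periodic at $y$ for $\tau,\tau'$ respectively. Let $H_0\le H$. Then $\tau$ is $H_0$-elementary at $y$ if and only if $h$ is abelian on $H_0$. Also, $\tau\approx_{H_0}\tau'$ at $y$ if and only if $h=h'$ on $H_0$. In particular $h$ is unique.*

*Proof.* Let $H'$ be a domain of $h$. The map $w\mapsto\mathrm{ad}_w\circ h$ is injective, and $(u,a)\in W\times H'$ acts on its image by $w\mapsto uwh(a)^{-1}$. Thus $\tau\approx_{H'}h$ at $y$, where $h$ is viewed as a constant cocycle. The same holds for $\tau'$ and $h'$. For constant cocycles both assertions follow from (P3) and its analogue for measures. ∎

The next proof is a variant of Popa's untwisting argument [Pop, Fur07].

**Lemma 3.5.** *Assume that $C\times C$ is ergodic on $Y$, and that:*

* *$\tau\approx_{H_2}1$ and $\tau'\approx_{H_1}1$;*
* *$\tau\approx_{H_3}\tau'$ on a set of positive measure;*
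* *no non-trivial element of $W$ is $H_1$-periodic under conjugation by $\tau$.*

*Then almost everywhere, some non-abelian germ $H_1\dashrightarrow W$ is periodic for $\tau$.*

*Proof.* After cohomologies, $\tau$ and $\tau'$ come from cocycles $\sigma,\sigma'$ of $C$ over $Y'=Y/H_2$ and $Y''=Y/H_1$. By ergodicity these two factors are independent. Take an $H_3$-invariant subset of $Y\times W$ of positive measure, with fibers of bounded size. Let $\xi$ be the conditional expectation of its indicator function on $Y'\times Y''\times W$. The function
$$\eta(y,y',w)=\int_{Y''}\sum_{u\in W}\xi(y,z,wu)\,\xi(y',z,u)\,dz$$
is nonzero and integrable. It is invariant for the cocycle $w\mapsto\sigma(a,y)w\sigma(a,y')^{-1}$ over $Y'\times Y'$. So this cocycle has periodic points over an invariant set $E$ of positive measure.

If $w,w'$ are periodic at $(y,y')$, then $ww'^{-1}$ is periodic under conjugation at $y$, by (P1) and (P3). Hence there is a unique periodic point $J(y,y')$. By (P1) again, $E$ is almost everywhere symmetric and transitive, and $J(y,y')J(y',y'')=J(y,y'')$.

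The classes of $E$ of positive measure are permuted by $C$. Choose one; its stabilizer $C'$ has finite index. On this class, Fubini's theorem gives $J(y,y')=f(y)f(y')^{-1}$ for a measurable $f$. Equivariance of $J$ says that
$$h(a)=f(ay)^{-1}\sigma(a,y)f(y)\qquad(a\in C')$$
does not depend on $y$. So $h$ is a homomorphism, and the germ $\mathrm{ad}_{f(y)}\circ h$ is periodic at $y$.

If some $g\neq1$ centralized the image of $h$, then $f(y)gf(y)^{-1}$ would be periodic. Thus $h$ is non-abelian. The set where the conclusion holds is invariant and has positive measure, so it is conull. ∎

# Part II. Construction of invariant splittings

From now on, $\Gamma$ acts on a probability space $X$ and $c:\Gamma\times X\to\Delta$ is an arbitrary cocycle. Periodicity refers to the cocycle $(c(\gamma,x),\gamma)$, with values in $\Delta\times\Gamma$.

A *configuration* is a finite tuple of objects attached to $G$: elements, finitely generated subgroups, splittings of free factors and their vertices or edges, half-spaces, or germs from finitely generated subgroups of $\Gamma$ to $G$. A configuration is *periodic* if its orbit under the diagonal action of $G$ is. When no subgroup is named, a subgroup $H\le\Gamma$ and a point $x\in X$ are understood to be fixed.

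We use (P1) constantly: anything determined by periodic configurations up to finitely many choices is periodic.

## 4. Periodic free factors have periodic splittings

**Definition 4.1.** A non-abelian periodic free factor of $G$, possibly $G$ itself, is *averse* if it has no non-trivial periodic free splitting.

Let $B$ be averse and let $\mathcal F$ be a maximal periodic free factor system of $B$. Then $\mathcal F$ is non-sporadic, and $(B,\mathcal F)$ has no periodic proper factor.

**Lemma 4.2.**

1. *An averse factor has boundedly many maximal periodic free factor systems, and $G$ has boundedly many conjugacy classes of averse factors. The bounds depend only on $M$.*
2. *If $(B,\mathcal F)$ is periodic and non-sporadic, with no periodic proper factor, then $B$ contains an averse factor.*

*Proof.* (1) Take finitely many maximal periodic systems of an averse factor $B$. Let $R\le\mathrm{IA}(B)$ be the image of the subgroup of $\mathrm{IA}(G)$ that stabilizes $[B]$ and each of them. Every $R$-invariant object is periodic. So $R$ preserves no non-trivial free splitting, and the chosen systems are maximal $R$-invariant ones. Now apply (Q2).

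We bound the number of averse factors in a periodic factor $B$ by induction on its rank. If $B$ is averse, every smaller one lies in one of its maximal periodic systems. Otherwise $B$ has a non-trivial periodic free splitting. Every averse subfactor is elliptic in it, since its minimal subtree is periodic.

(2) Suppose not. Split $B$ along a periodic free splitting, then split its non-abelian vertex groups, and so on. This gives a finite periodic hierarchy. Apply (Q3) to the stabilizer of $\mathcal F$ and of all the groups and splittings in the hierarchy. We obtain an element $\varphi$ of this stabilizer that scales the length function $\ell$ of an $\mathbb R$-tree by a factor different from $1$.

Let $B'$ be a smallest group of the hierarchy that is not elliptic in this tree. It is not cyclic, because $\varphi$ preserves its conjugacy class. The vertex groups of its splitting $S$ are elliptic, so $\ell\le\mathrm{const}\cdot\ell_S$ on $B'$. But $\ell_S$ is $\varphi$-invariant, a contradiction. ∎

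**Lemma 4.3.** *Let $L$ act on $Y$ with a cocycle to $\mathrm{Out}(B,\mathcal F)$, where $\mathcal F$ is non-sporadic. Let $Y_H$ be the set where no proper factor is $H$-periodic. Then*
$$Y_{K_1}\cap Y_{K_2}=\emptyset\qquad\text{and}\qquad Y_P\subset Y_{K_1}\cup Y_{K_2}\subset Y_{K_3}.$$

*Proof.* The sets $Y_{K_1},Y_{K_2},Y_P$ are $L$-invariant. Suppose that $Y'=Y_{K_1}\cap Y_{K_2}$ has positive measure. Compose the map of Lemma 3.2(3) with the maps of (Q5), and take square roots. This gives almost $L$-invariant vectors in $L^2(Y'\times D)$. By Lemma 2.1 there is a nonzero invariant vector, hence a periodic proper factor, which is absurd.

So $K_2$ is tight on $Y_{K_1}$. Also, $K_3$ is tight on $Y_{K_1}\setminus Y_{K_3}$. Since $K_1\subset K_2K_3$, Lemma 3.2(2) applied to $K_1$ shows that $Y_{K_1}\setminus Y_{K_3}$ is null. The same holds for $Y_{K_2}\setminus Y_{K_3}$. Finally, $P=K_1K_2$ is tight on $Y_P\setminus(Y_{K_1}\cup Y_{K_2})$, so this set is null too. ∎

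**Proposition 4.4.** *At almost every $x$, no free factor of $G$ is $P$-averse.*

*Proof.* We first treat the groups $K_i$. Suppose that $K_i$-averse factors occur with positive probability, and let $r$ be the least rank for which they do. Let $n_i(x)$ be the number of their conjugacy classes of rank $r$. As the $K_i$ are conjugate, $r$ does not depend on $i$, and the bounded functions $n_i$ have the same positive integral.

Let $B$ be $K_1$-averse of rank $r$, with a maximal $K_1$-periodic system $\mathcal F$. By Lemma 4.2(1) and (P2), $(B,\mathcal F)$ is $L$-periodic. After reduction, Lemma 4.3 shows that $(B,\mathcal F)$ has a $K_2$-periodic proper factor, and no $K_3$-periodic one. By Lemma 4.2(2) and the minimality of $r$, the factor $B$ is $K_3$-averse.

Moreover $B$ is not $K_2$-averse. Otherwise $\mathcal F$ would lie strictly below a maximal $K_2$-periodic system. That system would be $L$-periodic, contradicting the maximality of $\mathcal F$.

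Exchanging the indices $1$ and $2$, we obtain $n_3\ge n_1+n_2$. Integrating gives a contradiction. So there are no $K_i$-averse factors.

Finally, a $P$-averse factor and its maximal $P$-periodic systems would be $L$-periodic. By Lemmas 4.3 and 4.2(2), such a factor would contain a $K_1$-averse or a $K_2$-averse factor. ∎

## 5. Frozen splittings

For periodic configurations with trivial stabilizer in $G$, write $d\approx d'$ if the pair $(d,d')$ is periodic. By (P1), this is a $G$-invariant equivalence relation.

### 5.1 Extremal half-spaces

A periodic half-space $U$ of a periodic free factor $B$ is *extremal* if every half-space $U'\approx U$ of $B$ satisfies $U'\subset U$ or $\partial B\setminus U'\subset U$. This notion is modelled on the edges with trivial stabilizer in the tree of cylinders of [GH, Section 6].

**Lemma 5.1.** *An extremal half-space $U$ is nested with every periodic half-space of $B$. Every periodic element of $B$ is elliptic in the splitting defined by $U$. In particular, $B$ has at most $6M-6$ orbits of extremal half-spaces.*

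*Proof.* Two orbits of half-spaces contain only finitely many orbits of non-nested pairs. So a periodic $U'$ not nested with $U$ satisfies $U'\approx U$, contradicting extremality.

Let $g$ be periodic and hyperbolic. After conjugation, its axis contains the edge of $U$. There are finitely many orbits of such pairs $(g,U)$, so $g^{\pm1}U\approx U$. One of these two half-spaces strictly contains $U$, again a contradiction. ∎

### 5.2 A canonical cyclic splitting

A subgroup of $G$ is *frozen* if every finite tuple of its elements is periodic. Two frozen subgroups with non-abelian intersection generate a frozen subgroup. So each non-abelian frozen subgroup of $B$ lies in a unique maximal frozen subgroup of $B$, called a *block*. Blocks are closed under roots and are self-normalizing, by (P1).

Let $\mathbb T(B)$ be the bipartite graph whose vertices are the blocks, and the maximal cyclic subgroups contained in at least two blocks. Its edges are given by inclusion. If $B$ is cyclic, let $\mathbb T(B)$ be a point.

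**Lemma 5.2.** *Assume that no free factor is averse. Let $B$ be a non-abelian periodic free factor with no extremal half-space. Then $\mathbb T(B)$ is a periodic splitting of $B$, possibly a point, in which every periodic element is elliptic.*

*Proof.* We argue by induction on the rank. Let $S$ be a periodic free splitting of $B$ with as many orbits of edges as possible. By (Q1), its vertex groups are elliptic in every periodic free splitting of $B$. If $B$ acts freely on $S$, the stabilizer of $S$ in $\mathrm{Out}(B)$ is finite, so $B$ is frozen and we are done. Assume otherwise.

*Step 1. If $e$ ends at a vertex $v$ with $B_v\ne1$, then $g_ee\approx e$ for some $g_e\in B_v\setminus\{1\}$.*

If not, the edges ending at $v$ and equivalent to $e$ lie in distinct orbits. If there were two or more, pulling them away from $v$ would refine $S$. So $e$ is the only one.

Let $U'\approx U_e$. The group $B_v$ is elliptic in the splitting of $U'$, so after taking the complement we may assume that $U'$ misses $\partial B_v$. By compactness, $U'$ meets finitely many branches at $v$. Their edges are then equivalent to $e$, so $U'\subset U_e$. Thus $U_e$ is extremal, a contradiction.

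We choose the elements $g_e$ equivariantly. They are periodic.

*Step 2. There is a periodic splitting of $B$ with infinite cyclic edge groups and frozen vertex groups.*

A non-abelian group $B_v$ has no extremal half-space. Otherwise, by Lemma 5.1, we could blow up $v$ into the corresponding splitting and attach each $e$ at the fixed vertex of $g_e$. This would be a periodic free splitting in which $B_v$ is not elliptic.

By induction, we may therefore blow up each such $v$ into $\mathbb T(B_v)$, attaching $e$ at one of the finitely many vertices fixed by $g_e$. Fold the terminal third of each edge $e$ from Step 1 with its $\langle g_e\rangle$-translates. Then collapse all edges whose stabilizer is still trivial.

A new vertex corresponds to a component $\mathcal C$ of the complement in $S$ of the vertices with non-trivial stabilizer. Its group is generated by the stabilizer of $\mathcal C$ and the elements $g_e$ with $e$ in $\mathcal C$. As $\mathcal C$ is locally finite, its edges are all equivalent. So this group lies in $\{g:ge\approx e\}$, which is frozen. The minimal subtree is the required splitting.

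*Step 3. Conclusion.*

If this splitting is a point, $B$ is frozen. Otherwise let $S'$ be its tree of cylinders for the commutation relation [GL]. This is a periodic bipartite splitting with frozen vertex groups. Vertices of one kind have non-abelian groups. Those of the other kind have finite valence, and their groups are pairwise distinct maximal cyclic subgroups.

Let $u,u'$ be non-abelian vertices whose groups lie in the same block $W$. Generators of $B_u$, of $B_{u'}$ and of the edge groups along $[u,u']$ form a periodic tuple. So these edge groups lie in $W$. Each non-abelian vertex inside $[u,u']$ has two non-commuting such edge groups, so its group lies in $W$ too.

Hence the stars of the non-abelian vertices belonging to a given block form a subtree. Identify all these vertices, and identify edges with the same endpoints. The result is a tree; let $S''$ be its minimal subtree. It is periodic, since it depends on finitely many choices at the cyclic vertices. Its non-abelian vertex groups are pairwise distinct blocks.

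Suppose that a periodic element is hyperbolic in $S''$. Take consecutive vertices $z,u,z',u',z''$ on its axis, with $z,z',z''$ cyclic. They form a periodic configuration. So $\langle B_z,B_{z'},B_{z''}\rangle$ is frozen, and it meets both $B_u$ and $B_{u'}$ in non-abelian subgroups. This gives $B_u=B_{u'}$, a contradiction.

Thus periodic elements are elliptic, and so every block is a vertex group. It follows that $S''=\mathbb T(B)$. ∎

### 5.3 Existence of frozen splittings

A splitting of $G$ is *$H$-frozen* if it is $H$-periodic, its edge groups are trivial or cyclic, and its vertex groups are non-trivial and frozen for $H$. It may be a point.

**Proposition 5.3.** *At almost every $x$, there is an $L$-periodic $P$-frozen splitting of $G$.*

*Proof.* Let $S$ be an $L$-periodic free splitting of $G$, possibly trivial, with as many orbits of edges as possible. If $G$ acts freely on $S$, then $G$ is frozen and we take a point. Assume otherwise.

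Any $L$-periodic splitting $S_v$ of a vertex group $G_v$ extends to an $L$-periodic refinement of $S$. Indeed, let $e$ end at $v$. The stabilizer in $\Delta$ of the class of $(S,e,S_v)$ lifts to $\mathrm{Aut}(G)$ by fixing $e$, and so acts on $S_v$. Lemmas 2.1 and 3.1 provide an $L$-periodic attaching vertex for $e$.

By Lemma 5.1 and (P2), a $P$-extremal half-space of a non-abelian $G_v$ would be $L$-periodic. There is none, by the maximality of $S$. By Proposition 4.4 and Lemma 5.2, the graph $\mathbb T(G_v)$ defined by $P$ is a splitting. It is $L$-periodic by (P2).

Refine $S$ using these splittings. Then remove the vertices with trivial group, by collapsing edges that join them to vertices with non-trivial group. ∎

## 6. Twisted half-spaces

**Definition 6.1.** Let $\Theta_H(x)$ be the set of half-spaces $U\subset\partial G$ that are $H$-extremal at $x$, and such that $H$ preserves no measure on $\partial G\setminus U$ at $x$. Here we reduce to the stabilizer of the class of $U$, and lift it to $\mathrm{Aut}(G)$ by fixing $U$.

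The set $\Theta_H(x)$ consists of at most $6M-6$ orbits of $G$, and
$$\Theta_{\gamma H\gamma^{-1}}(\gamma x)=c(\gamma,x)\,\Theta_H(x).\tag{2}$$

### 6.1 Reading $\Theta_H$ in a frozen splitting

Let $T$ be $H$-frozen at $x$. Let $Q_T\le\Delta$ be the group that preserves $T$ and each orbit of oriented edges, and acts on each vertex group as a conjugation. We reduce the cocycle to $Q_T$.

Let $e$ be an edge with trivial stabilizer, ending at a vertex $w$ with $G_w$ non-abelian. The lift of $q\in Q_T$ fixing $e$ acts on $G_w$ as conjugation by a unique element $t_e(q)\in G_w$. The map $t_e$ is a homomorphism. Composing it with the reduced cocycle gives a $G_w$-valued cocycle $\tau_e$. We call $e$ *$H$-active* where $\tau_e$ is not $H$-elementary.

Let $e'$ be another such edge ending at $w$. For $g\in G_w$, the lift fixing $e$ sends $ge'$ to $t_e(q)\,g\,t_{e'}(q)^{-1}e'$. Therefore
$$e\approx_He'\iff\tau_e\approx_H\tau_{e'}.\tag{3}$$
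An *$H$-packet* is an equivalence class of $H$-active edges ending at a given vertex.

**Lemma 6.2.** *Packets are finite. Sending a packet to the union of its tails is a $G$-equivariant bijection onto $\Theta_H(x)$.*

*Proof.* Let $e$ be active and end at $w$. No point with cyclic or trivial stabilizer in $G_w$ is periodic for $\tau_e$. This has two consequences. If $f$ ends at $w$ and $(e,f)$ is periodic, then $G_f=1$ and $f$ is in the packet of $e$. Also, the packet cannot contain both $f$ and $gf$ with $g\ne1$. So the packet is finite, and the union $U$ of its tails is a periodic half-space.

Suppose that $H$ preserves a measure on $\partial G\setminus U$. This measure gives no mass to $\partial G_w$, since $e$ is active. Its projection to the set of branches at $w$ gives a periodic pair $(e,f)$ with $f$ outside the packet, which is impossible.

Now let $U'\approx U$. The set $U'\cap\partial G_w$ is periodic for $\tau_e$, so it cannot be a proper nonempty clopen subset of $\partial G_w$. After taking the complement, $U'$ misses $\partial G_w$. It then meets finitely many branches at $w$, whose edges must lie in the packet. So $U'\subset U$, and $U\in\Theta_H(x)$.

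If two packets give the same $U$, the vertex of each lies on the terminal side of every edge of the other. Distinct edges from the two packets then have disjoint tails, so the packets coincide.

Conversely, let $U\in\Theta_H(x)$. Let $\bar T$ be obtained from $T$ by collapsing the edges with non-trivial stabilizer. By Lemma 5.1, the vertex groups of $T$ are elliptic in the splitting of $U$. So are those of $\bar T$, since they are glued from them along non-trivial groups. Moreover this splitting and $\bar T$ have a common refinement.

It follows that $U$ or its complement is a finite union $U_{e_1}\sqcup\dots\sqcup U_{e_k}$, where the $e_i$ end at a common vertex of $\bar T$. Each $e_i$ is equivalent to $U$. If this union is the complement of $U$, extremality forces $k=1$, and we reverse $e_1$. So we may assume that the union is $U$.

Let $w$ be the endpoint of $e_1$ in $T$. Since $\partial G_w\subset\partial G\setminus U$, the group $H$ preserves no measure on $\partial G_w$. So $G_w$ is non-abelian and $e_1$ is active. Let $U^+$ be the half-space of its packet. The half-spaces $U$ and $U^+$ are equivalent and extremal, and both miss $\partial G_w$. Hence each contains the other. ∎

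**Lemma 6.3.** *If $\Theta_K(x)=\emptyset$ on a set of positive measure, then $K$ has almost invariant vectors in $L^2(X\times\Delta)$.*

*Proof.* Over this set, take a reduction $Y$ to $Q_T$, with $T$ as in Proposition 5.3. No edge is $K$-active. So there is a $K$-equivariant map $Y\to\mathrm{Prob}(Z)$, where $Z=\prod_e\partial G_{w(e)}$ and $e$ runs over representatives of the edges for which $t_e$ is defined.

By Levitt's exact sequence ([Lev], [GH, Proposition 2.8]), $Q_T$ is the group of twists of $T$. This is a quotient of the product, over orbits of oriented edges, of the centralizers of $G_e$ in $G_{w(e)}$. The $t_e$ are the projections to the non-abelian factors, so their common kernel is abelian. Free groups act amenably on their boundaries, so $Q_T$ acts amenably on $Z$.

Integrating the resulting asymptotically equivariant maps $Z\to\mathrm{Prob}(Q_T)$ gives almost invariant probability densities on $Y\times Q_T$. Push them to $X\times\Delta$ and take square roots. ∎

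### 6.2 Pairs of pants

**Proposition 6.4.** *Let $C$ be a non-abelian free factor of $A$, possibly $A$ itself, and let $H_i=\kappa_i(C)$. At almost every $x$, in any $P$-frozen splitting, each $H_3$-packet is the union of one $H_1$-packet and one $H_2$-packet. Every $H_1$-packet and every $H_2$-packet occurs in this way.*

*Consequently there are bijections $\Theta_{H_1}(x)\simeq\Theta_{H_2}(x)\simeq\Theta_{H_3}(x)$ under which $U_3=U_1\sqcup U_2$. Moreover $\Theta_{H_1}(x)\cap\Theta_{H_2}(x)=\emptyset$.*

*Proof.* By Lemma 3.3, the $H_3$-active edges are the disjoint union of the $H_1$-active and the $H_2$-active ones.

Let $e,e'$ be $H_1$-active and end at the same vertex $w$. Then $\tau_e\approx_{H_2}1\approx_{H_2}\tau_{e'}$. Since $H_1H_2=H_3H_2$, (3) and (P4) give
$$e\approx_{H_1}e'\iff e\approx_{H_1H_2}e'\iff e\approx_{H_3}e'.$$
So inclusion defines a $G$-equivariant injection from $H_1$-packets to $H_3$-packets. By Lemma 6.2, $|\Theta_{H_1}(x)/G|\le|\Theta_{H_3}(x)/G|$. The two sides have the same integral by (2), so the injection is almost everywhere onto. The same argument applies to $H_2$.

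Finally, $H_2$ preserves a measure on $\partial G_w$ through $\tau_e$. So the half-space of the $H_1$-packet of $e$ is not in $\Theta_{H_2}(x)$. ∎

# Part III. Rigidity of measurable embeddings

## 7. Twisted half-spaces depend only on a sphere

The next lemma is purely algebraic. Its proof is a big powers argument in the style of Baumslag [Bau].

**Lemma 7.1.** *Let $h,h':A\dashrightarrow G$ be germs. Assume that for every $\varphi$ in a finite-index subgroup $\mathcal A\le\mathrm{Aut}(A)$, there are $\psi\in\mathrm{Aut}(G)$ and $z\in G$ with*
$$h\varphi=\psi h,\qquad h'\varphi=\mathrm{ad}_z\,\psi h'.$$

1. *If $h$ is non-abelian on one rank two free factor, it is non-abelian on all of them.*
2. *If $h$ and $h'$ are equal and non-abelian on one rank two free factor, then $h=h'$.*

*Proof.* Suppose that a property of rank two free factors passes from $\langle x_1,x_2\rangle$ to $\langle x_3,x_4\rangle$ for every ordered basis $(x_i)$ of $A$. Then it holds for all such factors or for none, because an elementary Nielsen move leaves one of these two factors unchanged.

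Fix a basis. Let $A'$ be a characteristic subgroup of finite index $p$ on which $h,h'$ are defined. For $w\in\langle x_3,x_4\rangle$ and $i=1,2$, let $\varphi_{i,w}$ be the automorphism $x_i\mapsto wx_i$. Choose $C'\le A'\cap\langle x_3,x_4\rangle$ of finite index with $\varphi_{i,w}\in\mathcal A$ for all $w\in C'$.

Consider the finitely many homomorphisms $C'\to G$ obtained by precomposing $h$ or $h'$ with conjugation by $x_i^j$, for $i=1,2$ and $0\le j<p$. Let $\beta_1,\dots,\beta_m$ be the distinct non-abelian ones. Given $g\in G\setminus\{1\}$, call $w\in[C',C']$ *generic* if the elements $g,\beta_1(w),\dots,\beta_m(w)$ pairwise do not commute.

Generic elements exist. Embed $G$ in $\mathrm{PSL}_2(\mathbb C)$, and shrink $C'$ so that the Zariski closure of its image under $(\beta_1,\dots,\beta_m)$ is connected. This closure surjects onto each factor, so it is semisimple and $[C',C']$ is dense in it. Its projection to two factors is either everything or the graph of a non-trivial inner automorphism. So each non-commutation condition is Zariski open and nonempty.

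For generic $w$, the abelian homomorphisms in our family vanish on $w$. Powers of non-commuting elements of $G$ cancel by a bounded amount. Hence, if $h$ is non-abelian on $C'$,
$$h\big((w^kx_i)^p\big)=\prod_{j=0}^{p-1}h(x_i^jwx_i^{-j})^k\cdot h(x_i^p)\ \xrightarrow[k\to\infty]{}\ h(w)^{+\infty}\in\partial G.\tag{4}$$
The same holds for $h'$.

(1) Assume that $h$ is non-abelian on $\langle x_3,x_4\rangle$. By (4), $h\varphi_{1,w^k}(x_1^p)\ne1$ for large $k$. So $g=h(x_1^p)$ is non-trivial. Choose $w$ generic for this $g$. By (4), $h((w^kx_2)^p)$ does not commute with $g$ for large $k$. Thus $h\varphi_{2,w^k}$, and therefore $h$, is non-abelian on $\langle x_1,x_2\rangle$.

(2) Assume that $h,h'$ are equal and non-abelian on $\langle x_1,x_2\rangle$. By (1) and its proof, they are non-abelian on $C'$ and $g=h(x_1^p)\ne1$. For $w\in C'$, let $\psi_w,z_w$ correspond to $\varphi_{2,w}$. Then $z_w$ is the unique element such that
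$$h'\varphi_{2,w}=\mathrm{ad}_{z_w}h\varphi_{2,w}\quad\text{on }\langle x_1,x_2\rangle.$$
Evaluating at $x_1^p$ shows that $\psi_w$ fixes $g$ and that $z_w$ centralizes $g$. So the element attached to $\varphi_{2,w}\varphi_{2,w'}$ is $z_w\psi_w(z_{w'})=z_wz_{w'}$. Thus $w\mapsto z_w$ is a homomorphism to a cyclic group, and it vanishes on $[C',C']$.

For generic $w$, we get $h((w^kx_2)^p)=h'((w^kx_2)^p)$ for all $k$. By (4), $h(w)$ and $h'(w)$ commute. Genericity gives $h=h'$ on $\langle x_3,x_4\rangle$.

So $h=h'$ on every rank two free factor. For $a\in A'$, apply this to a factor and to its conjugate by $a$. It shows that $h(a)^{-1}h'(a)$ centralizes a non-abelian group, so $h(a)=h'(a)$. ∎

**Proposition 7.2.** *Let $\alpha$ be a sphere. The set $\Theta_H(x)$ is the same for all rank two free factors $H$ of $K_\alpha$.*

*Proof.* A Nielsen move changes a rank two factor inside a factor of rank at most three. Every corank one factor of $K_\alpha$ is conjugate to $K_1$. So it suffices to compare the groups $\kappa_1(C)$, for rank two free factors $C$ of $A$. We identify $K_1$ with $A$.

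Let $T$ be given by Proposition 5.3, and let $e$ be a $K_1$-active edge ending at $w$. By Proposition 6.4, there is a $K_2$-active edge $f$ ending at $w$ with $\tau_e\approx_{K_3}\tau_f$. By Lemma 3.3, on almost every $P$-ergodic component of the reduction where $e$ is $K_1$-active, the hypotheses of Lemma 3.5 hold for some $f$. Here we use that periodicity, being defined by invariant vectors, is compatible with ergodic decomposition.

By Lemmas 3.5 and 3.4, there is thus a unique non-abelian germ $h_e:K_1\dashrightarrow G_w$ such that $(T,e,h_e)$ is $K_1$-periodic. By (P2), this configuration is $L$-periodic.

Let $e,e'$ be $K_1$-active. Consider the pair of conjugacy classes of $h_e$ and $h_{e'}$, modulo the action of $\Delta$. It is an $L$-periodic point of a set on which $\Delta$ acts trivially. By (P3), its $L$-orbit is finite. Since $L$ contains $\mathrm{Aut}(A)$, Lemma 7.1 applies to $h_e,h_{e'}$.

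Every $C$-active edge is $K_1$-active. By Lemma 3.4, a $K_1$-active edge $e$ is $C$-active exactly when $h_e$ is non-abelian on $C$. This does not depend on $C$, by Lemma 7.1(1). Two such edges ending at $w$ are $C$-equivalent exactly when their germs agree on $C$. This does not depend on $C$ either, by Lemma 7.1(2). So the packets do not depend on $C$, and Lemma 6.2 concludes. ∎

We denote this common set by $\Theta_\alpha(x)$, and often omit $x$. By (2),
$$\Theta_{\gamma\alpha}(\gamma x)=c(\gamma,x)\,\Theta_\alpha(x).\tag{5}$$
In particular, the elements of $\Theta_\alpha$ are periodic under the stabilizer of $\alpha$. Proposition 6.4 now reads as follows.

**(Pants)** *If $(\alpha,\beta,\delta)$ is a tripod, then $\Theta_\alpha\cap\Theta_\beta=\emptyset$, and there is a bijection $U\mapsto U_\beta$ from $\Theta_\alpha$ to $\Theta_\beta$ with $U\sqcup U_\beta\in\Theta_{\bar\delta}$.*

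## 8. Building the cover

**Lemma 8.1.** *For every sphere $\alpha$, the set $\Theta_{\bar\alpha}$ consists of the complements of the elements of $\Theta_\alpha$. If $\alpha\ne\alpha'$ are spheres appearing as oriented edges of one free splitting, then $\Theta_\alpha\cup\Theta_{\alpha'}$ is nested and $\Theta_\alpha\cap\Theta_{\alpha'}=\emptyset$.*

*Proof.* Let $S$ be the splitting with at most two edges determined by $\alpha,\alpha'$. Its quotient is a rose with vertex group of rank at least $N-2$, or a circle with two vertex groups of positive ranks adding up to $N-1$.

Suppose first that $\alpha$ ends at a vertex group of rank at least two. Twists by this group give a rank two free factor of $K_\alpha$ that fixes $\alpha'$. For this factor, the elements of $\Theta_\alpha$ are extremal and those of $\Theta_{\alpha'}$ are periodic. So they are nested, by Lemma 5.1.

Now let $(\alpha,\beta,\delta)$ be a tripod, and let $U\in\Theta_\alpha$. By the case just treated, the half-spaces $U$, $U_\beta$, $U_\delta$, $U\sqcup U_\beta$ and $U\sqcup U_\delta$ are tails in a single free splitting. There, the edge of $U$ ends at a trivalent vertex. The two other tails at this vertex are
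$$\{U_\beta,\ (U\sqcup U_\beta)^c\}=\{U_\delta,\ (U\sqcup U_\delta)^c\}.$$
As $U_\beta\ne U_\delta$, we get $U_\beta^c=U\sqcup U_\delta\in\Theta_{\bar\beta}$. Every element of $\Theta_\beta$ has the form $U_\beta$, and $\beta$ is arbitrary. This proves the first assertion.

For the second assertion we may now reverse both spheres if necessary. So assume that $\alpha'$ ends at a vertex group of $S$ of rank at least three. Nestedness follows as above.

Refine $S$ by creating a loop $\beta$ at the endpoint of $\alpha$. Pull the terminal ends of $\alpha$ and $\beta$ together, to form a tripod $(\alpha,\beta,\delta)$. The edge $\alpha'$ still ends at a group of rank at least two. So some rank two free factor $H$ of $K_{\alpha'}$ fixes $\alpha$, $\beta$ and $\delta$.

Let $U\in\Theta_\alpha$. The edges of $U$ and $U_\beta$ meet at a trivalent vertex of an $H$-periodic splitting, so $U\approx_HU_\beta$. Neither $U_\beta$ nor its complement is contained in $U$. Hence $U$ is not $H$-extremal, and $U\notin\Theta_{\alpha'}$. ∎

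**Proposition 8.2.** *The set $X_1=\{x:\Theta_\alpha(x)\ne\emptyset\}$ is independent of $\alpha$ and is $\Gamma$-invariant. It carries a measurable map $x\mapsto\iota_x\in\mathrm{Cov}$ satisfying (1). Any measurable map satisfying (1) on an invariant set is a restriction of this one.*

*Proof.* Call a free splitting $\Sigma$ of $F$ *admissible* if $F$ acts freely and $\Sigma/F$ has no separating edge. Every admissible splitting is a collapse of a trivalent one. Any two are connected by collapses and refinements among admissible splittings, since reduced Outer space is connected [CV]. If $\Sigma$ is trivalent, $\Sigma/F$ has no cut vertex, so the three edges ending at any vertex form a tripod.

*Construction.* Let $\Sigma$ be admissible. By Lemma 8.1, the sets $\Theta_\alpha(x)$, for the oriented edges $\alpha$ of $\Sigma/F$, partition the tails of a free splitting $\widetilde\Sigma$ of $G$. We label each oriented edge of $\widetilde\Sigma$ by its sphere. Opposite edges receive opposite labels.

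Assume that $\Sigma$ is trivalent and that $\widetilde\Sigma$ is not a point. Let $(\alpha,\beta,\delta)$ be the tripod at a vertex of $\Sigma/F$. By (Pants), every edge labelled $\alpha$ ends at a trivalent vertex whose incoming labels are $\alpha,\beta,\delta$. So $G$ acts freely on $\widetilde\Sigma$, and the labels define a covering of finite graphs
$$\widetilde\Sigma/G\longrightarrow\Sigma/F.$$
In particular every label occurs. The covering lifts to a label-preserving isomorphism $\widetilde\Sigma\to\Sigma$. This isomorphism is equivariant for an injection $\iota:G\to F$ with finite-index image.

If $\Sigma_0$ is an admissible collapse of $\Sigma$, we obtain a label-preserving $\iota$-equivariant isomorphism $\widetilde\Sigma_0\to\Sigma_0$. The label-preserving automorphisms of $\Sigma_0$ are the elements of $F$. So $\Sigma_0$ already determines the class of $\iota$ in $\mathrm{Cov}$.

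By connectedness, all the sets $\Theta_\alpha(x)$ are nonempty, and this class $\iota_x$ does not depend on $\Sigma$. It is measurable in $x$. Equation (5) gives the invariance of $X_1$, and (1).

*Uniqueness.* Let $\iota'_x$ satisfy (1). Then $\iota'_x$ is $\Gamma$-periodic at $x$. Use it to identify $G$ with a finite-index subgroup of $F$. By (P1), any configuration whose $F$-orbit is fixed by $K$ is $K$-periodic at $x$. In particular the tree of $\alpha_1$ is a $K$-frozen splitting of $G$.

The lift of $\kappa_1(a)$ fixing $e_s$ acts on the terminal vertex group of $e_s$ as $\mathrm{ad}_a$, and acts trivially on the initial vertex group. So the edges labelled $\bar\alpha_1$ are not active. For $u\in F$, the germ $\kappa_1(a)\mapsto uau^{-1}$ is periodic for $\tau_{ue_s}$. By Lemma 3.4, every edge labelled $\alpha_1$ is active and forms a packet on its own.

By Lemma 6.2, $\Theta_{\alpha_1}(x)$ is the set of tails of $\alpha_1$, viewed in $\partial G$ through $\iota'_x$. By (1) and (5), the same holds for every sphere. So $x\in X_1$, and the construction returns $\iota_x=\iota'_x$. ∎

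## 9. Proofs of the main theorems

*Proof of Theorem 1.4.* By Lemma 6.3, the set $\Theta_{\alpha_1}(x)=\Theta_K(x)$ is almost everywhere nonempty. Apply Proposition 8.2. ∎

*Proof of Theorem 1.3.* A fundamental domain for $\Delta$ identifies the coupling $\Omega$ with a skew product $X\times\Delta$, for some cocycle $c$ over a finite measure space $X$. Since $\Gamma$ has a fundamental domain, the representation of $K$ on $L^2(\Omega)$ is a multiple of the regular representation. It has no almost invariant vectors, as $K$ is non-amenable.

Equivariant maps $\Omega\to\mathrm{Cov}$ are exactly the maps $(x,\psi)\mapsto\iota_x\circ\psi$, where $\iota_x$ satisfies (1). So Theorem 1.4 gives the first assertion. The set $\mathrm{Cov}$ is nonempty only if $N-1$ divides $M-1$. In that case [BV, Proposition 2.5] embeds a finite-index subgroup of $\Gamma$ in $\Delta$, which yields a coupling. ∎

*Proof of Corollary 1.5.* Each of these groups embeds in some $\Delta=\mathrm{Out}(G)$ so as to preserve a nonempty finite set of non-trivial conjugacy classes of $G$. For $\mathrm{Aut}(F_M)$, take $G=F_M*\mathbb Z$. A coupling from $\Gamma$ to such a group gives a cocycle into it, which satisfies the hypothesis of Theorem 1.4 when viewed in $\Delta$.

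By (1), the images of these classes under $\iota_x$ define a $\Gamma$-invariant probability measure on the non-trivial conjugacy classes of $F$. This is impossible, since $\Gamma$ has no finite orbit on them. ∎

The last proof adapts Furman's method [Fur99] to couplings of infinite covolume.

*Proof of Theorem 1.2.* Virtually isomorphic groups are measure equivalent, and couplings can be composed. This gives the "if" direction.

Conversely, write the two given couplings as skew products, with cocycles
$$c_1:\Gamma\times X\to\Lambda,\qquad c_2:\Lambda\times Z\to\Delta$$
over probability spaces. Their composition corresponds to the action $\gamma(x,z)=(\gamma x,c_1(\gamma,x)z)$ and the cocycle $c_2(c_1(\gamma,x),z)$. Theorem 1.3 gives a map $\iota:X\times Z\to\mathrm{Cov}$ satisfying (1).

The group $\Gamma$ acts freely on $\mathrm{Cov}$, by uniqueness of roots. The group $\Delta$ acts with finite stabilizers, namely the deck groups. Equip $Z\times\mathrm{Cov}$ with the product measure $m$. Let $\Lambda$ act on it through $c_2$, and let $\Gamma$ act on the second coordinate. These actions commute.

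As a $\Lambda$-space, $Z\times\mathrm{Cov}$ is a disjoint union of quotients of the coupling $Z\times\Delta$ by finite subgroups of $\Delta$. So for sets $f,f'$ of finite measure,
$$m(f\cap\lambda f')\to0\quad\text{as }\lambda\to\infty\text{ in }\Lambda.\tag{6}$$

Let $f_x\subset Z\times\mathrm{Cov}$ be the graph of $\iota(x,\cdot)$, modulo null sets. Then $f_{\gamma x}=\gamma\,c_1(\gamma,x)f_x$. Consider
$$Y=\{(x,x',\lambda)\in X\times X\times\Lambda:\ m(f_x\cap\lambda f_{x'})>1/2\}.$$
This set is invariant under $(x,x',\lambda)\mapsto(\gamma x,\gamma x',c_1(\gamma,x)\lambda c_1(\gamma,x')^{-1})$. By (6) it has finite fibers over $X\times X$, so it is a countable union of invariant sets of finite measure.

Over $Y\times Z$, both $f_x$ and $\lambda f_{x'}$ are graphs of maps satisfying (1), for the same cocycle. By the uniqueness in Proposition 8.2, $f_x=\lambda f_{x'}$ almost everywhere on $Y$. The measure algebra is separable, so $(x,x',1)\in Y$ for a set of pairs of positive measure. Hence $x\mapsto f_x$ takes some value $f$ with positive probability.

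Let $\mathcal S$ be the $(\Gamma\times\Lambda)$-orbit of $f$, and let $E\le\Gamma\times\Lambda$ be its stabilizer. The set $X'=\{x:f_x\in\mathcal S\}$ is invariant and has positive measure. It maps equivariantly to the transitive $\Gamma$-set $\Lambda\backslash\mathcal S$, which is therefore finite. So $E$ projects onto a finite-index subgroup of $\Gamma$, with finite kernel by (6). Since $\Gamma$ acts freely on $\mathcal S$, the group $E$ embeds in $\Lambda$. Its image is the required subgroup.

Finally, assume that the coupling $X\times\Lambda$ is a measure equivalence. The map $X'\times\Lambda\to\mathcal S$ given by $(x,\lambda)\mapsto\lambda^{-1}f_x$ is equivariant, so its fibers all have the same positive measure. The fibers over representatives of $\Gamma\backslash\mathcal S$ form a fundamental domain for $\Gamma$ in $X'\times\Lambda$. This domain has finite measure, so $\Gamma\backslash\mathcal S$ is finite. Thus the image of $E$ has finite index in $\Lambda$. ∎
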